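# Growth rates and limit shapes of indecomposable summands in tensor powers of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every characteristic $p>0$ we determine the growth rate of the number of summands of the $n$th tensor power of the vector representation of $GL_M$, for $M\sim c\sqrt n$, and we show that the summands have a limit shape. The case $c=\infty$ concerns the largest simple modules of symmetric groups. The main tool is a modular analog of the hook integral.

*Mathematics Subject Classification 2020.* Primary: 20C30, 20G05; Secondary: 05E10, 31A15, 60F10.

*Keywords.* Tensor powers, modular representations, RoCK blocks, limit shapes, logarithmic energy.

## 1. Introduction and main results

The multiplicities of the summands of tensor space are the dimensions of the simple modules of symmetric groups, and in positive characteristic these dimensions are not known. We show that the largest of them can nevertheless be described asymptotically, even when the rank grows with the exponent.

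Fix a field $\mathbf k$ of characteristic $p>0$, and let $V_M$ be the vector representation of $GL_M$.

**Definition 1.1.** Let $b_n^M$ be the number of indecomposable summands of $V_M^{\otimes n}$, with multiplicities.

For $\lambda\vdash n$ let $D_\lambda$ be the $(1^n)$-weight space of the simple polynomial representation $L(\lambda)$. It is a simple $\mathbf k\mathfrak S_n$-module if $\lambda$ is $p$-restricted, and zero otherwise. The tilting representation of highest weight $\lambda'$ occurs $\dim D_\lambda$ times in $V_M^{\otimes n}$, so
$$b_n^M=\sum_{\lambda\vdash n,\ \lambda_1\le M}\dim D_\lambda .$$
This gives the following at once.

**Lemma 1.2.** We have $b_n^M\le M^n$ and $b_n^M\le\sqrt{n!}\,e^{O(\sqrt n)}$. Moreover, $b_n^M$ is independent of $M$ for $M\ge\sqrt{2pn}$. ∎

Coulembier, Ostrik and Tubbenhauer [COT] proved that $\sqrt[n]{b_n^M}\to M$ for fixed $M$. The two bounds meet when $M$ has order $\sqrt n$. In characteristic zero that range is governed by the theory of Logan–Shepp and Vershik–Kerov [LS, VK]: the hook formula becomes a hook integral, which has a unique optimizer. We establish such a theory in characteristic $p$.

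**Definition 1.3.** A *shape* is a bounded, concave, nondecreasing function $h$ on $[0,\infty)$ with $h(0)=0$ and $h'(0)<\infty$. Its *area* is $h(\infty)$ and its *width* is $h'(0)$. Its column at $y>0$ has length $k_h(y)=|\{x:h'(x)>y\}|$.

For a partition $\lambda$, let $h_\lambda$ be the linear interpolation of $k\mapsto\lambda_1+\dots+\lambda_k$, and put $h^t_\lambda(x)=t^{-2}h_\lambda(tx)$. Convergence of shapes is uniform unless stated otherwise.

**Theorem 1.4.** For every prime $p$ and every $c\in(0,\infty]$ there are a number $\beta_p(c)>0$ and a shape $h_{p,c}$ such that the following holds whenever $n\to\infty$ and $M/\sqrt n\to c$.

(a) We have $b_n^M=\sqrt{n!}\;\beta_p(c)^{n}e^{o(n)}$.

(b) For every $\varepsilon>0$ there is $\eta>0$ such that, for large $n$, all but a proportion $e^{-\eta n}$ of the summands of $V_M^{\otimes n}$ satisfy $\|h_\lambda^{\sqrt n}-h_{p,c}\|_\infty<\varepsilon$.

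In particular, the labels of the largest simple $\mathbf k\mathfrak S_n$-modules converge to $h_{p,\infty}$.

Both $\beta_p(c)$ and $h_{p,c}$ come from a functional $J_p$ on shapes. It is given in Definition 4.1 by a logarithmic energy problem on the $p$-ary tree, without reference to representation theory.

**Theorem 1.5.** Let $h$ be a shape of area one.

(a) If $\lambda\vdash n$, $n\to\infty$ and $h_\lambda^{\sqrt n}\to h$, then
$$\limsup\frac1n\log\frac{\dim D_\lambda}{\sqrt{n!}}\le J_p(h)-\frac12 .$$

(b) If $J_p(h)>-\infty$, then equality holds, with a limit, for some such sequence.

(c) Among shapes of area one and width at most $c$, the unique maximizer of $J_p$ is $h_{p,c}$, and $\log\beta_p(c)=J_p(h_{p,c})-\frac12$.

**Remark 1.6.**

(a) Theorem 1.5 finds the largest dimension among the simple modules of a given macroscopic shape. It does not claim that they all have this dimension.

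(b) We have no closed formula for $\beta_p(c)$. It is obtained in (5.1) from concave quadratic problems, and cutting the tree at depth $R$ causes an error $O(p^{-2R})$.

The closest results in the literature are as follows.

**Remark 1.7.**

(a) In characteristic zero the range $M\sim c\sqrt n$ was studied by Biane [Bi] and Mkrtchyan [Mk]. See [AE] for recent work on the largest dimension.

(b) In characteristic $p$, the refinements of [COT] in [CEOT, La, LaS] concern $M=2$. Lower bounds for $\dim D_\lambda$ are given in [KMT]. Rostam [Ro] found the limit shape of the $p$-regularization of a Plancherel partition, a problem that does not involve $\dim D_\lambda$.

(c) Our representation-theoretic input is Turner's theorem on RoCK blocks [Tu] and $\mathfrak{sl}_2$-categorification [CR]. Separated runners outside RoCK blocks appear in [JM], and in the random partitions of [NO]. Section 3 adapts the determinant reduction for Nikishin systems [NS] and arrives at a discrete version of the Cauchy interaction of [BGS]. Real-rootedness statements like Lemma 3.3 belong to total positivity, see [LP]. The passage to the limit follows the pattern of constrained energy problems [DS].

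The hook formula is replaced by an exact formula with positive terms. Here is its simplest case.

**Example 1.8.** Let $p=2$ and $W=\{4/(\pi^2j^2): j=1,3,5,\dots\}$. Suppose $\lambda'=(2m-1,\dots,2,1)+2\kappa'$ with $\kappa_1\le2m$. A limiting case of Proposition 3.1 reads
$$\frac{\dim D_\lambda}{n!}=\sum_{A\subset W,\ |A|=m}\ \prod_{w\in A}2w\prod_{\{w,w'\}\subset A}(w-w')^2\cdot\operatorname{ch}L(\kappa)(W\setminus A).$$
The first three power sums of $W$ are $\frac12,\frac16,\frac1{15}$. For $m=1$ and $\kappa=(2)$ we get $\dim D_{(2,2,1)}=5!\,(\frac16-\frac2{15})=4$, as we should.

## 2. Separated representations

Write $\ell_\lambda=\operatorname{ch}L(\lambda)$, an element of the ring $\mathrm{Sym}$ of symmetric functions. Let $\omega$ be the usual involution of $\mathrm{Sym}$, and put $E(x)=\sum e_kx^k$ and $\epsilon_i=(-1)^{i-1}$. Let $\mathrm{Sym}_a$ be the span of the $s_\lambda$ with $\lambda_1\le a$. It is also spanned by the corresponding $\ell_\lambda$, and by the products of at most $a$ of the $e_k$.

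**Notation 2.1.** Let $p\mid M$. A *type* is $\alpha\in\mathbb N^p$ with $\sum i\alpha_i=M$. Put
$$M_j=\alpha_{j+1}+\dots+\alpha_p,\qquad m_i=M_0+\dots+M_{i-1}-iM/p .$$
Then $0\le m_i\le M$, $m_0=m_p=0$, and
$$\alpha_i=2m_i-m_{i-1}-m_{i+1}\quad(i<p),\qquad \alpha_p=M/p-m_{p-1}.\tag{2.1}$$
We write $Q(m)=\frac12\sum_{j=0}^{p-1}(m_{j+1}-m_j)^2$.

The abacus of $\lambda$ has beads at $\lambda'_a+M-a$ for $a\ge1$. Position $pr+j$, with $0\le j<p$, lies in row $r$ on runner $j$. If $\lambda_1\le M$, then all negative positions are occupied and we ignore them.

Consider all $\lambda$ whose core has $M_j$ beads on runner $j$. Let $(\mu^0,\dots,\mu^{p-1})$ be the $p$-quotient read from the abacus. Let $\operatorname{sgn}\lambda=\pm1$ be the parity of the number of beads jumped on the way from the core. We identify
$$s_\lambda=\operatorname{sgn}\lambda\cdot s_{\mu^0}(Y_0)\cdots s_{\mu^{p-1}}(Y_{p-1})$$
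for alphabets $Y_j$. Multiplication by the $k$th power sum of $Y_j$ then moves a bead by $k$ rows on runner $j$, with the fermionic sign. Put $X_i=Y_0+\dots+Y_{i-1}$ and
$$\Theta_\alpha(f_1,\dots,f_p)=\prod_{i=1}^p(\omega f_i)(\epsilon_iX_i)\in \mathrm{Sym},$$
where $\epsilon_i$ multiplies each variable. This multilinear map depends only on $\alpha_1,\dots,\alpha_{p-1}$.

**Proposition 2.2.**

(a) If $\lambda^i_1\le\alpha_i$ for all $i$, then $\Theta_\alpha(\ell_{\lambda^1},\dots,\ell_{\lambda^p})=\pm\ell_\lambda$ for some $\lambda$ with $\lambda_1\le M$. We call such $\lambda$ *separated* and write $\lambda=[\alpha;\lambda^1,\dots,\lambda^p]$.

(b) For every $\lambda$ with $\lambda_1\le M$ there are a separated $\kappa$ and $d\le pM$ such that $\ell_\lambda\le e_1^d\ell_\kappa$ coefficientwise and $h_\kappa\le h_\lambda\le h_\kappa+d$.

Before the proof we record a generating function. Take sets $Z_i$ of $\alpha_i$ variables, and put $U_j=Z_{j+1}\cup\dots\cup Z_p$. Let
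$$g_{jk}(z)=\sum_re_{pr+j-k}z^r,\qquad G=\det\big(g_{jk}(z)\big),$$
with rows indexed by the pairs $(j,z)$, $z\in U_j$, and columns by $0\le k<M$. By the Cauchy–Binet and Jacobi–Trudi formulas,
$$G=\pm\prod_j\operatorname{Van}(U_j)\sum_\lambda\operatorname{sgn}\lambda\cdot s_\lambda\prod_js_{\mu^j}(U_j),$$
where $\operatorname{Van}$ is the Vandermonde determinant. Since $\sum U_jY_j=\sum Z_iX_i$, the Cauchy identity gives
$$G=\pm\prod_j\operatorname{Van}(U_j)\cdot\Theta_\alpha\Big(\prod_{z\in Z_1}E(\epsilon_1z),\dots,\prod_{z\in Z_p}E(\epsilon_pz)\Big).\tag{2.2}$$
In particular $\Theta_\alpha$ maps $\bigotimes\mathrm{Sym}_{\alpha_i}$ into $\mathrm{Sym}_M$.

### 2.1. Proof of Proposition 2.2(a) – RoCK blocks

Suppose first that $\alpha_1,\dots,\alpha_{p-1}$ are large compared to $\sum|\lambda^i|$. Up to Scopes equivalence we are in a RoCK block. There $\lambda$ is restricted if and only if $\mu^{p-1}=\emptyset$, which holds if and only if $\lambda_1$ equals the first part of the core.

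We use the following theorem of Turner [Tu, Theorem 132 and Corollary 134]. It extends the formula of [CT, LM] to arbitrary weight; see also [KM].

> Let $\kappa$ be restricted in a RoCK block, with quotient $(\nu^0,\dots,\nu^{p-2},\emptyset)$. Then $[\nabla(\lambda):L(\kappa)]=[S^{\lambda'}:D^{\kappa'}]$ is the coefficient of $\prod_{i<p}(\omega\ell_{(\nu^{i-1})'})(T_i)$ in
> $$\prod_{j=0}^{p-1}\sum_\rho s_{\mu^j/\rho}(T_{j+1})\,s_{\rho'}(T_j),\qquad T_0=T_p=0 .$$

In this block $\operatorname{sgn}\lambda=\prod(-1)^{j|\mu^j|}$, and $Y_j=X_{j+1}-X_j$. So for restricted $\lambda$ and $T_i=\epsilon_iX_i$ $(i<p)$, the displayed product is $s_\lambda$. Every composition factor $L(\kappa)$ of such a $\nabla(\lambda)$ has $\kappa_1\le\lambda_1$ and is therefore restricted.

Inverting the unitriangular matrix of restricted rows and columns proves (a) for $\lambda^p=\emptyset$. By the Murnaghan–Nakayama rule, the last argument $f_p$ multiplies $\Theta_\alpha$ by the Frobenius twist of $f_p$. Steinberg's tensor product theorem then gives (a) for all $\lambda^p$.

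### 2.2. Proof of Proposition 2.2(a) – general case

Regard $\mathrm{Sym}$ as the fermionic Fock space. For $a\neq b$ let $\mathsf m_{a,b}$ be the sum over $r$ of the operators moving a bead from $b+pr$ to $a+pr$. Let $v=\Theta_\alpha(\ell_{\lambda^1},\dots,\ell_{\lambda^p})$. Bernstein's vertex operators give, for $1\le i<p$,
$$\sum_dx^{-d}\,\mathsf m_{i-1-pd,\,i}\,v=\pm x^{\alpha_i+1}\,H(x)\;v\big(Y_{i-1}-x^{-1},\,Y_i+x^{-1}\big).$$
Here $H(x)$ is the generating series of the complete symmetric functions of $Y_{i-1}-Y_i$.

Among the $X_k$ the substitution changes only $X_i$. Since $\ell_{\lambda^i}\in\mathrm{Sym}_{\alpha_i}$, the last factor has degree at most $\alpha_i$ in $x^{-1}$. Hence the terms with $d\ge0$ vanish. Taking commutators,
$$\mathsf m_{j-pd,\,k}\,v=0\qquad(0\le j<k<p,\ d\ge0).\tag{2.3}$$

Let $\pi$ be the affine permutation that shifts runner $j$ by $N(p-1-2j)$ rows, for $N$ large. Write $\pi=s_{r_l}\cdots s_{r_1}$ in reduced form, where $s_r$ exchanges $r-1$ and $r$ periodically. Let $\dot s_r$ be the usual lift through the $\mathfrak{sl}_2$-action with $\mathsf E_r=\mathsf m_{r-1,r}$. Put $v_h=\dot s_{r_h}\cdots\dot s_{r_1}v$.

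The lift of $\pi$ sends cores to cores up to sign, and commutes with the power sums of each $Y_j$. So $\pm v_l$ is a simple character by Section 2.1.

Up to sign, $\mathsf E_{r_h}v_{h-1}$ is a conjugate of $\mathsf m_{a,b}v$ for an inversion $a<b$, $\pi(a)>\pi(b)$. Every such operator is of the form in (2.3). So $v_{h-1}$ is killed by $\mathsf E=\mathsf E_{r_h}$, and for some $d$ we have
$$v_{h-1}=\pm\mathsf E^{(d)}v_h,\qquad \mathsf E^{d+1}v_h=0 .$$
Translation functors categorify this $\mathfrak{sl}_2$-action, for a general linear group whose rank is large and such that the last row is not affected [CR, §7.5]. In an $\mathfrak{sl}_2$-categorification, the maximal nonzero divided power of $\mathsf E$ sends a simple object to a simple object [CR, Proposition 5.20]. Descending induction shows that $\pm v$ is a simple character. ∎

### 2.3. Proof of Proposition 2.2(b)

Call $\lambda$ *sorted* if the beads in each row occupy an initial segment of the runners.

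*Sorted partitions are separated.* Let $\alpha_i$ be the number of rows with $i$ beads, and label these rows as $r(z)$ for $z\in Z_i$. Let $f$ be the coefficient of $\prod_i\prod_{z\in Z_i}z^{i\,r(z)}$ in $G$. By (2.2) and (a), $f$ is a combination of separated simple characters.

On the other hand, $f$ is a signed sum of Schur functions. Their abaci arise from that of $\lambda$ by moving the beads of each row along their runners, by amounts $d_j$ with sum zero. In one row this changes the sum of the squared bead positions by
$$p^2\sum d_j^2+2p\sum d_j\big(j-\tfrac{p-1}2\big)\ \ge\ p\sum|d_j| .$$
If $\ell_\lambda$ occurs in $s_\kappa$, then $\kappa'\trianglelefteq\lambda'$, so the sum of squares for $\kappa$ is at most that for $\lambda$. Thus $\ell_\lambda$ has coefficient $\pm1$ in $f$, and $\lambda$ is separated.

*Reduction to the sorted case.* If $\lambda$ is not sorted, move a bead from a runner $j>0$ to an adjacent gap on runner $j-1$. This removes one box and gives $\lambda^-$. Since $s_\lambda$ occurs in $e_1s_{\lambda^-}$, some composition factor $L(\kappa)$ of $\nabla(\lambda^-)$ has $[V\otimes L(\kappa):L(\lambda)]>0$. Hence $\ell_\lambda\le e_1\ell_\kappa$ and $h_\kappa\le h_\lambda\le h_\kappa+1$.

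By linkage, $\kappa$ and $\lambda^-$ have the same core. So the sum of the runner numbers of the beads has dropped by one. After at most $pM$ steps we reach a sorted partition. ∎

## 3. A positive character formula and consequences

Evaluate symmetric functions at positive reals $\xi=(\xi_1,\dots,\xi_N)$ with $p\mid N$. Let $\Delta_i(z)$ be the leading $i\times i$ minor of $g(z)=(g_{jk}(z))_{0\le j,k<p}$. It has constant term $1$ and degree $iN/p$, and $\Delta_p=\prod(1+\epsilon_p\xi_a^pz)$. Define $W_i$ by
$$\Delta_i(z)=\prod_{w\in W_i}(1+\epsilon_iwz).$$
Let $u_j(z)=(u_{jk}(z))_k$ be the combination of rows $0,\dots,j$ of $g$ whose first $j+1$ entries are $0,\dots,0,1$. For $i<p$ and $w\in W_i$ put
$$\varrho_w=w^2\,\big|\operatorname{Res}_{z=-\epsilon_i/w}u_{i-1,i}\big| .$$

**Proposition 3.1.** For $i<p$, the set $W_i$ consists of distinct positive numbers, and $\varrho_w>0$. If $\lambda=[\alpha;\lambda^1,\dots,\lambda^p]$, then
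$$\ell_\lambda(\xi)=\ell_{\lambda^p}(\xi^p)\sum_{A_i\subset W_i,\ |A_i|=m_i}\operatorname{wt}(A)\prod_{i<p}\ell_{\lambda^i}(W_i\setminus A_i),\tag{3.1}$$
where, with $A_p=\emptyset$,
$$\operatorname{wt}(A)=\prod_{i<p}\frac{\prod_{w\in A_i}\varrho_w\prod_{\{w,w'\}\subset A_i}(w-w')^2}{\prod_{w\in A_i,\,w'\in A_{i+1}}(w+w')} .$$

We first use this to find the highest weight.

**Corollary 3.2.** For $p\mid k$ we have
$$h_\lambda(k)=\max_l\Big\{pQ(m)-pQ(m-l)-\sum l_i+p\sum_{i=1}^ph_{\lambda^i}(ik/p-l_i)\Big\},$$
where the maximum is over integers $0\le l_i\le\min(m_i,ik/p)$.

*Proof.* Let $\xi$ consist of $k$ entries $\vartheta$ and $N'$ entries $1$, for a large multiple $N'$ of $p$. Then $h_\lambda(k)$ is the degree of $\ell_\lambda(\xi)$ in $\vartheta$.

As $\vartheta\to\infty$, the matrix $\vartheta^{-k}z^{-k/p}g(z)$ tends to the matrix for $1^{N'}$. So $iN'/p$ points of $W_i$, and their weights, converge to those for $1^{N'}$. Similarly $\xi/\vartheta\to1^k$. The numbers $w$ and $\varrho_w$ are homogeneous in $\xi$ of degrees $p$ and $p-1$. So the other $ik/p$ points are asymptotic to distinct multiples of $\vartheta^p$, with $\varrho_w\asymp\vartheta^{p-1}$.

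A term of (3.1) in which $A_i$ contains $l_i$ large points therefore has the displayed order of growth. All terms are nonnegative, so there is no cancellation. ∎

### 3.1. Proof of Proposition 3.1 – positivity

**Lemma 3.3.** Let $1\le i<p$. The zeros $z_0$ of $\Delta_i$ are simple and satisfy $\epsilon_iz_0<0$. There are nonzero reals $r(z_0)$, all of one sign, such that
$$u_{i-1}(z)=u_{i-1}(\infty)+\sum_{z_0}\frac{r(z_0)}{z-z_0}\,u_i(z_0).\tag{3.2}$$

*Proof.* Fix $z\neq0$ and consider complex sequences with $R_{k+p}=zR_k$. Let $\operatorname{var}R$ be the sum, over one period, of the angles in $[0,\pi]$ between consecutive nonzero terms. The step $R_k\mapsto R_k+\xi_aR_{k+1}$ does not increase $\operatorname{var}$: inserting the new terms between the old ones leaves it unchanged, and deleting terms cannot increase it.

The combination $\sum_{j<i}a_jg_{jk}(z)$ results from applying these $N$ steps to the sequence with first period $(a_0,\dots,a_{i-1},0,\dots,0)$. At every stage
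$$\operatorname{var}R\le(i-1)\pi+|\arg\epsilon_iz| .\tag{3.3}$$
For the initial sequence this is clear if some $a_j=0$. Otherwise it is the triangle inequality for the directions of $a_0,-a_1,a_2,\dots,(-1)^iza_0$.

Suppose $\Delta_i(z)=0$, and choose $a\ne0$ such that the final sequence has $R_0=\dots=R_{i-1}=0$. At the last stage where these entries are not all zero, $R_0,\dots,R_i$ is a geometric progression with negative ratio. Then $\operatorname{var}R\ge i\pi$, and (3.3) forces $\epsilon_iz<0$.

For nonreal $z$ we may therefore prescribe the final $R_0,\dots,R_{i-1}$. Take $R_{i-1}=1$, and let the earlier entries be real, continue the alternation of signs, and tend to zero. Then $R_i\to v=u_{i-1,i}(z)$, and $R_p$ has the direction of $\epsilon_iz$. If $v\neq0$, then (3.3) gives
$$|\arg v|+|\arg(\epsilon_iz/v)|\le|\arg\epsilon_iz| .$$
So $\epsilon_iu_{i-1,i}$ maps the upper half-plane into its closure. Its poles are therefore simple, with residues of one sign.

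At a zero $z_0$ of $\Delta_i$ we have $\Delta_{i\pm1}(z_0)\ne0$, since those minors vanish only on the opposite ray. The value of $\Delta_iu_{i-1}$ at $z_0$ is a combination of rows $0,\dots,i-1$ in which the last row has coefficient $\Delta_{i-1}(z_0)$. Its first $i$ entries vanish. Since $\Delta_{i+1}(z_0)\neq0$, it is a nonzero multiple of $u_i(z_0)$. Hence the order of the zero $z_0$ equals the order of the pole of $u_{i-1,i}$, which is one. Finally, $u_{i-1}$ is bounded at infinity, which gives (3.2). ∎

### 3.2. Proof of Proposition 3.1 – the determinant

Row $(j,z)$ of $G$ has entries $z^rg_{jk}(z)$, for $k<p$ and $r<M/p$. Replacing $g_{jk}$ by $u_{jk}$ extracts the factor $\prod_i\prod_{z\in Z_i}\Delta_i(z)$.

We now eliminate the columns with $k=0,1,\dots$ in turn. Suppose that at stage $j$ the rows of type $j$ are indexed by $U=U_j\cup S_j$, where $S_j$ is a set of $m_j$ zeros of $\Delta_j$. Then $|U|=M/p+m_{j+1}$. Let $P(x)=\prod_{z\in U}(x-z)$, and replace these rows by
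$$\sum_{z\in U}\frac{z^l}{P'(z)}\operatorname{row}(j,z),\qquad0\le l<|U| .$$
This extracts $\pm\operatorname{Van}(U)$.

In the columns with $k=j$, the new rows with $l\ge m_{j+1}$ form an anti-unitriangular block, and all other remaining rows vanish. By (3.2), the new row with index $l<m_{j+1}$ is
$$-\sum_{\Delta_{j+1}(z_0)=0}\frac{r(z_0)z_0^l}{P(z_0)}\operatorname{row}(j+1,z_0).$$
Expanding these rows gives a sum over sets $S_{j+1}$ of $m_{j+1}$ zeros, with coefficient $\pm\operatorname{Van}(S_{j+1})\prod r(z_0)/P(z_0)$. This is stage $j+1$.

Writing $(S-S')=\prod_{z\in S,z'\in S'}(z-z')$, we obtain
$$\frac{G}{\prod_j\operatorname{Van}(U_j)}=\pm\prod_i\prod_{z\in Z_i}\Delta_i(z)\sum_S\prod_{i<p}\frac{\operatorname{Van}(S_i)^2\prod_{z_0\in S_i}r(z_0)}{(Z_i-S_i)(S_{i-1}-S_i)} .$$
Substitute $z_0=-\epsilon_i/w$. Each $w$ acquires the exponent $\alpha_i-2(m_i-1)+m_{i-1}+m_{i+1}=2$. By Lemma 3.3, the sign of a term does not depend on $S$.

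Comparing coefficients with (2.2) gives (3.1) up to an overall sign. Both sides are nonnegative, so the sign is positive. ∎

## 4. The hook integral and consequences

A *profile* is a function
$$\Phi(x)=\gamma x+\int\log(1+xe^s)\,d\sigma(s),$$
where $\gamma\ge0$, $\sigma$ is a positive measure on $\mathbb R$, and $\Phi(1)<\infty$. We also write $\Phi$ for the measure $\sigma$. With $q=e^{\pi\sqrt{-1}/p}$ and $1\le i\le p$, put
$$K_i\Phi(x)=\sum_{j=1-i,\,3-i,\dots,\,i-1}\Phi(q^jx^{1/p}).$$
By Stieltjes inversion this is a profile with $\gamma=0$. The measure $K_p\Phi$ is the image of $\sigma$ under $s\mapsto ps$. For $i<p$ the mass of $(s,\infty)$ is $\frac1\pi\operatorname{Im}\Phi(q^ie^{-s/p})$, so the density is continuous and positive if $\Phi\ne0$. On measures, $K_i$ multiplies total mass by $i/p$.

For a finite measure $\nu$ let $F_\nu(s)$ be the mass of $(-\infty,s)$ if $s<0$, and of $(s,\infty)$ if $s>0$. Put
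$$\Lambda(\nu)=\int s_+\,d\nu,\qquad \mathsf B(\nu)=\int F_\nu^2\,ds .$$
Let $\mathsf S$ and $\mathsf T$ be the bilinear forms with the nonnegative kernels $-\log(1-e^{-|s-s'|})$ and $\log(1+e^{-|s-s'|})$. We abbreviate $\mathsf S(\nu)=\mathsf S(\nu,\nu)$, and likewise for $\mathsf T$. On the level of kernels,
$$\log|e^s-e^{s'}|=\max(s,s')-\mathsf S,\quad\log(e^s+e^{s'})=\max(s,s')+\mathsf T,\quad\max(s,s')=s_++s'_+-\mathsf B.\tag{4.1}$$
For $\nu=(\nu_1,\dots,\nu_{p-1})$ with masses $m_i$, and $\nu_p=0$, the continuum version of $\log\operatorname{wt}$ is therefore
$$I(\nu)=\sum_{i<p}(2m_i-m_{i-1}-m_{i+1})\Lambda(\nu_i)-\mathcal E(\nu),$$
$$\mathcal E(\nu)=\int Q(F_\nu)\,ds+\sum_{i<p}\big(\mathsf S(\nu_i)+\mathsf T(\nu_i,\nu_{i+1})\big).$$
Finally, for $k\geq 0$ put
$$\Phi^-(k)=\inf_u\Big(\int(s-u)_+\,d\sigma+ku\Big),\qquad\Phi^+(k)=\inf_u\big(\Phi(e^{-u})+ku\big).$$

**Definition 4.1.** A *tree* of depth $R$ with root $(\Phi,c)$ is indexed by the words $v$ of length at most $R$ in the letters $1,\dots,p$. Each word carries a profile $\Phi_v$, a number $\alpha_v\ge0$ and a shape $h_v$ of width at most $\alpha_v$, starting with $\Phi_\emptyset=\Phi$ and $\alpha_\emptyset=c$. Each word with $|v|<R$ also carries finite positive measures $\nu_v=(\nu_{v,i})_{i<p}$, with masses $m_i$, such that:

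- $\Phi_{vi}=K_i\Phi_v-\nu_{v,i}$, where $\nu_{v,p}=0$;
- the $\alpha_{vi}$ are given by (2.1) with $M=\alpha_v$;
- $h_v(x)=p\max_l\{Q(m)-Q(m-l)+\sum_ih_{vi}(ix/p-l_i)\}$, over real $0\le l_i\le\min(m_i,ix/p)$.

The shape of the tree is $h_\emptyset$. Put
$$\mathcal F_R^\pm=\sum_{|v|<R}I(\nu_v)+\sum_{|v|=R}\int_0^{\alpha_v}\Phi_v^\pm(k_{h_v}(y))\,dy,$$
and call $\mathcal F_R^-$ the *value* of the tree. Then $J_p(h)$ is the supremum of the values of all finite trees with shape $h$, root profile $\Phi(x)=x$, and $c=h'(0)$.

Now let $t\to\infty$, and let $\xi=\xi(t)$ be finite families of positive reals. We write $\xi\to\Phi$ if
$$\sum(\xi_a+\xi_a^{-1})\le t^{O(1)}\qquad\text{and}\qquad t^{-1}\log E(x)\to\Phi(x)\quad(x>0).$$
The second condition says that $t^{-1}\sum\log(1+\xi_a)\delta_{\log\xi_a}$ converges weakly on $[-\infty,\infty]$ to $\gamma\delta_{-\infty}+\log(1+e^s)\sigma$. In particular $s_+$ is uniformly integrable, and the convergence is locally uniform on $\mathbb C\setminus(-\infty,0]$. Adding boundedly many entries $1$, or deleting boundedly many entries, does not change the limit.

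**Proposition 4.2.** Let $\xi\to\Phi$ and $M/t\to c<\infty$.

(a) For every finite tree with root $(\Phi,c)$, shape $h$ and value $\mathcal F>-\infty$, there are $\lambda$ with $\lambda_1\le M$, $h^t_\lambda\to h$ and $\liminf t^{-2}\log\ell_\lambda(\xi)\ge\mathcal F$.

(b) Suppose $\lambda_1\le M$, $|\lambda|=O(t^2)$ and $\ell_\lambda(\xi)\ge e^{-O(t^2)}$. Then there are a subsequence and an infinite tree with root $(\Phi,c)$ such that $h_\lambda^t\to h_\emptyset$ pointwise, and $\limsup t^{-2}\log\ell_\lambda(\xi)\le\mathcal F^+_R$ for every $R$.

We draw the consequences first. Put $P_t(\lambda)=t^{|\lambda|}\dim D_\lambda/|\lambda|!$.

**Lemma 4.3.** For $\Phi(x)=x$, Proposition 4.2 holds with $P_t(\lambda)$ in place of $\ell_\lambda(\xi)$. In (b) the bound on $|\lambda|$ is then automatic, and the convergence is uniform.

*Proof.* We have $P_t(\lambda)\le\prod_{j\le M}t^{\lambda'_j}/\lambda'_j!$. So $P_t(\lambda)\ge e^{-O(t^2)}$ forces $|\lambda|=O(t^2)$. It also forces the columns longer than $Ct$ to contain $O(t^2/\log C)$ boxes, for large $C$. This gives the last two claims.

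Let $\xi$ consist of $N=\lceil t^5\rceil$ entries $t/N$, so that $\xi\to\Phi$. A restricted $L(\lambda)$ embeds in tensor space [Gr, §6.4]. There the Schur algebra maps each weight space injectively into that of weight $(1^n)$. Hence, for $GL_N$,
$$\tbinom Nn\dim D_\lambda\le\dim L(\lambda)\le\tbinom{N+n-1}n\dim D_\lambda,$$
and $\ell_\lambda(\xi)\sim P_t(\lambda)$ for $n=O(t^2)$.

For general $\lambda=\kappa+p\mu$ with $\kappa$ restricted, Steinberg's theorem gives $\ell_\lambda(\xi)\le t^{-|\mu|}\ell_\kappa(\xi)\le t^{-|\mu|}e^{tM}$. So in (a) we have $|\mu|=o(t^2)$, and we may replace $\lambda$ by $\kappa$. ∎

Given a tree, replace each shape at depth $R$ by the rectangle of width $\alpha_v$ whose column length $k_v$ is the $\Phi_v$-mass of $(0,\infty)$. This gives a tree of depth $R$ that depends only on the measures $\nu_v$. Call its shape $h^R$. Its value is
$$\mathcal G_R(\nu)=\sum_{|v|<R}I(\nu_v)+\sum_{|v|=R}\alpha_v\Lambda(\Phi_v).$$

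**Lemma 4.4.** For a tree with root $(x,c)$ and shape $h$, and $R\ge1$, we have
$$\mathcal F_R^+\le\mathcal F_R^-+3p^{-R}\big(Rc^2+h(\infty)\big),\tag{4.2}$$
$$\mathcal F_R^+\le\mathcal G_R+9cp^{-2R}-p^{-R}\|h-h^R\|_\infty.\tag{4.3}$$

*Proof.* Let $v=i_1\cdots i_R$ and $a=p^{-R}$. Then $K_v:=K_{i_R}\cdots K_{i_1}(x)=d_vx^a$ with $0\le d_v\le\prod i_j$. This profile has density $d_v\frac{a\sin\pi a}\pi e^{-as}$. The measure $K_v-\Phi_v$ is positive of mass at most $Rc$, and $\sum_v\alpha_v\prod i_j=c$. Moreover,
$$\int e^{-|s-u|}d\Phi_v\le\int e^{-|s-u|}dK_v\le3a\,K_v\big((u,\infty)\big).$$

If $d_v=0$ or $k=0$, then $\Phi_v^+(k)=\Phi_v^-(k)$. Otherwise choose $u$ such that $(u,\infty)$ has $\Phi_v$-mass $k$. This gives $\Phi_v^+(k)\le\Phi_v^-(k)+3a(k+Rc)$. Since $\sum_vh_v(\infty)\le h(\infty)$, we get (4.2).

Taking $u=\pm1$ in the definition of $\Phi_v^+$ gives
$$\Phi_v^+(k)\le\Lambda(\Phi_v)+e\int e^{-|s|}d\Phi_v-|k-k_v|\le\Lambda(\Phi_v)+9d_va^2-|k-k_v| .$$
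The recursion for shapes shows that $\|h-h^R\|_\infty\le p^R\sum_v\int_0^{\alpha_v}|k_{h_v}-k_v|\,dy$. This gives (4.3). ∎

*Proof of Theorem 1.5(a) and (b).* If $|\lambda|=n\sim t^2$, then
$$\tfrac1n\log\big(\dim D_\lambda/\sqrt{n!}\big)=\tfrac1n\log P_t(\lambda)-\tfrac12+o(1).$$
For restricted $\lambda$ we have $\lambda_1-pk\le h_\lambda(k)/k\le\lambda_1$, so $h^t_\lambda\to h$ implies $\lambda_1/t\to h'(0)$.

For (a), pass to a subsequence realizing the upper limit, which we may assume finite. Apply Lemma 4.3 with $M=\lambda_1$, and let $R\to\infty$ in (4.2). For (b), apply Lemma 4.3 to trees whose values tend to $J_p(h)$, and take a diagonal sequence. ∎

### 4.1. Preparation for the proof: the sets $W_i$

**Lemma 4.5.** Let $\xi\to\Phi$, $p\mid N$ and $i<p$. Then $W_i\to K_i\Phi$ and $\varrho_w\le t^{O(1)}$. If $\Phi\ne0$, then on each compact subinterval of $(0,\infty)$ the gaps of $W_i$ and the weights $\varrho_w$ are of order $1/t$.

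*Proof.* Both $\sum w=|\Delta_i'(0)|$ and $\sum\varrho_w=|u'_{i-1,i}(0)|$ are fixed polynomials in $e_1,\dots,e_p$, so they are $t^{O(1)}$.

Since $g_{jk}(z)=\frac1p\sum_{y^p=z}E(y)y^{k-j}$, the Cauchy–Binet formula gives
$$\Delta_i(z)=\sum_Ya_Y\prod_{y\in Y}E(y),\qquad a_Y=p^{-i}\prod_{\{y,y'\}\subset Y}|1-y/y'|^2 .$$
Here $Y$ runs over the $i$-element sets of $p$th roots of $z$. The same formula with the extra factor $\sum_{y\in Y}y$ gives $\Delta_iu_{i-1,i}$. The formula also shows that inverting $\xi$ inverts $W_i$, which bounds $\sum w^{-1}$.

If $\Phi=0$, then $1\le\Delta_i(\epsilon_ix)\le O(1)E(x^{1/p})^i$ finishes the proof. Otherwise, on each circle $|E(y)|$ decreases with $|\arg y|$, and $\operatorname{Re}\Phi(y)$ decreases strictly. So the sets $Y$ closest to the positive axis dominate exponentially. For $z=\epsilon_ix$ with $x>0$ there is one such set, and we get $W_i\to K_i\Phi$.

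For $z=-\epsilon_ix^p$ there are two such sets, complex conjugate to each other. Put $\psi(x)=\arg E(q^ix)$, continued analytically. In a complex neighborhood of a compact interval of positive $x$ we have
$$\Delta_i=\Pi\cdot\big(\cos\psi+O(e^{-\eta t})\big),\qquad\Delta_iu_{i-1,i}=\Pi\cdot x\big(C\cos\psi+\cos(\psi+\pi i/p)+O(e^{-\eta t})\big).$$
Here $\Pi$ is analytic and nonvanishing, $C$ is a constant and $\eta>0$. Cauchy's estimates allow us to differentiate the errors. On the interval we have $\psi'\asymp t$. Since $\sin(\pi i/p)\ne0$, both the gaps and the residues have order $1/t$. ∎

For $A_i\subset W_i$ with $|A_i|=O(t)$, put $\nu_i^t=t^{-1}\sum_{w\in A_i}\delta_{\log w}$. Lemma 4.5 and (4.1) give
$$t^{-2}\log\operatorname{wt}(A)\le I^\circ(\nu^t)+O(t^{-1}\log t),\tag{4.4}$$
where $I^\circ$ is $I$ with the diagonal omitted from $\mathsf S$. Equality holds if $\Phi\ne0$ and the $A_i$ stay in a compact subinterval of $(0,\infty)$.

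### 4.2. Proof of Proposition 4.2 – lower bound

We use induction on the depth.

In depth zero, order $\xi$ decreasingly. Then $\ell_\lambda(\xi)\ge\prod_j\xi_1\cdots\xi_{\lambda_j'}$. We have $t^{-1}\log(\xi_1\cdots\xi_{\lfloor kt\rfloor})\to\Phi^-(k)$ uniformly for $k\le k_0$, whenever $k_0<\sigma(\mathbb R)$. Cut the columns of $h$ at length $k_0$, approximate by partitions, and let $k_0$ increase slowly to $\sigma(\mathbb R)$. The integrals converge because $\Phi^-$ is concave and bounded above. If $\sigma=0$, then $h=0$ and we take $\lambda=\emptyset$.

In positive depth, round $M$ and the number of variables down to multiples of $p$. Let $\nu=\nu_\emptyset$. If $\Phi=0$, then $\nu=0$ and we take all $A_i$ empty.

Otherwise choose compactly supported $\nu_i^\varepsilon\le\nu_i$ of mass $(1-\varepsilon)m_i$. By dominated convergence, $I(\nu^\varepsilon)\to I(\nu)$ as $\varepsilon\to0$. For large $t$ there is a type $\tilde\alpha$ with $\tilde\alpha_i=p\lfloor(1-\varepsilon)\alpha_it/p\rfloor$ for $i<p$, and then $\tilde m_i/t\to(1-\varepsilon)m_i$.

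Since $\nu_i^\varepsilon\le K_i\Phi$, we can choose $A_i\subset W_i$ of size $\tilde m_i$, inside a fixed compact interval, with $\nu_i^t\to\nu_i^\varepsilon$. By the bound on the gaps, pairs at distance less than $\eta$ contribute $O(\eta\log\frac1\eta)$ to $I^\circ(\nu^t)$. Hence $t^{-2}\log\operatorname{wt}(A)\to I(\nu^\varepsilon)$.

Now let $\varepsilon\to0$ slowly. Then $W_i\setminus A_i\to\Phi_i$ for $i<p$, $\xi^p\to\Phi_p$, and $\tilde\alpha_i/t\to\alpha_i$. The induction hypothesis supplies $\lambda^1,\dots,\lambda^p$, and we take $\lambda=[\tilde\alpha;\lambda^1,\dots,\lambda^p]$. The single term $A$ of (3.1) gives the lower bound, and Corollary 3.2 gives the shape. ∎

### 4.3. Proof of Proposition 4.2 – upper bound

We pass to subsequences freely. The functions $h^t_\lambda$ converge locally uniformly to a shape $h$, and the rescaled column lengths converge almost everywhere. We have $\ell_\lambda\le\prod_je_{\lambda'_j}$ and $e_k\le E(e^{-u})e^{ku}$. So Fatou's lemma gives the bound for $R=0$.

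Next round $M$ up to a multiple of $p$, and add entries $1$ to $\xi$ until $p\mid N$. By Proposition 2.2(b) we may assume $\lambda=[\alpha;\lambda^1,\dots,\lambda^p]$. This costs a factor $e^{O(t\log t)}$ and does not change $h$. The sum (3.1) has $e^{O(t\log t)}$ terms. Let $A$ give the largest.

Each factor $\ell_{\lambda^i}$ in this term is at most $\Delta_i(\epsilon_i)^{\alpha_i}=e^{O(t^2)}$, and $\Lambda(\nu_i^t)$ is bounded. Since $\ell_\lambda(\xi)\ge e^{-O(t^2)}$, it follows from (4.4) that $\int Q(F_{\nu^t})$ is bounded, and that each factor $\ell_{\lambda^i}$ is at least $e^{-O(t^2)}$.

As $Q$ is positive definite, no mass of $\nu^t$ escapes to $-\infty$. By uniform integrability, $\nu^t_i\to\nu_i\le K_i\Phi$ weakly and $\Lambda(\nu_i^t)\to\Lambda(\nu_i)$. All integrands in $\mathcal E$ are nonnegative. After truncating the kernel of $\mathsf S$, Fatou's lemma gives $\limsup I^\circ(\nu^t)\le I(\nu)$.

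Corollary 3.2 bounds the $|\lambda^i|$ and yields the recursion for shapes. So each $\lambda^i$ satisfies the hypotheses of (b), with the variables $W_i\setminus A_i$ or $\xi^p$. Iterating and taking a diagonal subsequence produces the tree. ∎

## 5. Concavity and consequences

Let $Z(c)$ be the supremum of the values of all finite trees with root $(x,c)$. We have $0\le Z(c)\le c$, by Lemma 4.3 and $P_t\le e^{tM}$. The families $\nu=(\nu_v)$ belonging to such trees form a convex set, on which $\mathcal G_R$ is quadratic.

**Proposition 5.1.** There is $\eta>0$ such that, for all $R$ and all $\nu,\nu'$ with root $(x,c)$ and finite $\mathcal G_R$,
$$\mathcal G_R\Big(\frac{\nu+\nu'}2\Big)\ge\frac{\mathcal G_R(\nu)+\mathcal G_R(\nu')}2+\eta\sum_{|v|<R}\sum_{i<p}\mathsf T(\Phi_{vi}-\Phi'_{vi}).$$

**Corollary 5.2.** Let $M/t\to c\in(0,\infty)$. Then $t^{-2}\log\max_{\lambda_1\le M}P_t(\lambda)\to Z(c)$. There is a shape $H_c$ such that $h_\lambda^t\to H_c$ whenever $\lambda_1\le M$ and $t^{-2}\log P_t(\lambda)\to Z(c)$. Moreover, $0\le Z(c)-\sup\mathcal G_R\le9cp^{-2R}$.

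*Proof.* The first claim follows from Lemma 4.3 and (4.3), since $\mathcal G_R\le Z(c)$. If $t^{-2}\log P_t(\lambda)\to Z(c)$, then by (4.3) every limiting tree satisfies
$$\mathcal G_R(\nu)\ge Z(c)-9cp^{-2R},\qquad\|h-h^R\|_\infty\le9cp^{-R}.$$
This gives the last claim, and shows that $\nu$ determines $h$.

Apply Proposition 5.1 to two limiting trees and let $R\to\infty$. We get $\mathsf T(\Phi_{vi}-\Phi'_{vi})=0$ for all $v$ and $i<p$. The form $\mathsf T$ is positive definite, see Section 5.2. By induction on $|v|$ we conclude $\nu=\nu'$. ∎

*Proof of Theorem 1.4 and Theorem 1.5(c).* By Lemma 1.2 we may assume $c<\infty$. Write $b_k=b_k^M$ and recall that $b_{k+l}\ge b_kb_l$. We first note that, for some constant $C$,
$$b_k\ge C^{-k}\sqrt{k!}\qquad(k\le n).$$
Indeed, $(p-1)(r,\dots,1)$ is a $p$-core of size $k_r=(p-1)\binom{r+1}2$ with hooks shorter than $pr$. So $b_{k_r}\ge k_r!/(pr)^{k_r}$ for $r\le M$. This handles all $k<k_{M+1}$, and any $k\le n$ is a sum of boundedly many such numbers.

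Choose $t$ such that $f(k)=t^kb_k/k!$ attains its maximum at points $n_-\le n\le n_+$. The inequalities
$$1\le f(n_+)\le(etM/n_+)^{n_+},\qquad f(n_-)\ge f(n_-+n)\ge f(n_-)\,(t/2n)^nb_n$$
show that $t\asymp\sqrt n$ and $n_+=O(n)$. Pass to a subsequence with $t/\sqrt n\to\tau_0$.

There are $e^{O(t)}$ partitions of $n_\pm$, so Corollary 5.2 applies to the largest terms of $f(n_\pm)$. Thus $n_-/t^2$ and $n_+/t^2$ have the same limit, and $d=n-n_-$ is $o(n)$. It follows that
$$f(n)\ge f(n_-)(t/n)^db_d\ge f(n_-)e^{-o(n)} .$$
Put $\phi(\tau)=\tau^2Z(c/\tau)-\log\tau-\frac12$. Along our subsequence, $\frac1n\log(b_n/\sqrt{n!})$ therefore tends to $\phi(\tau_0)$. By Corollary 5.2 its upper limit is at most $\phi(\tau)$ for every $\tau$. This proves Theorem 1.4(a), with
$$\log\beta_p(c)=\min_{\tau>0}\Big(\tau^2Z(c/\tau)-\log\tau-\frac12\Big).\tag{5.1}$$

Fix a minimizer $\tau$. If $\lambda\vdash n$, $\lambda_1\le M$ and $\dim D_\lambda\ge b_ne^{-o(n)}$, then Corollary 5.2 with $t=\tau\sqrt n$ gives
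$$h_\lambda^{\sqrt n}\to h_{p,c}:=\tau^2H_{c/\tau}(\,\cdot\,/\tau).$$
There are only $e^{O(\sqrt n)}$ partitions of $n$, so Theorem 1.4(b) follows.

Finally, let $h$ have area one, width at most $c$, and $J_p(h)>-\infty$. Apply the above to the sequence in Theorem 1.5(b), with $M=\max(\lambda_1,\lfloor c\sqrt n\rfloor)$. We get $J_p(h)-\frac12\le\log\beta_p(c)$, with equality only for $h=h_{p,c}$. Theorem 1.5(a) shows that equality does hold for $h_{p,c}$. ∎

### 5.1. Proof of Proposition 5.1 – the quadratic part

From now on $\nu_v$ and $\alpha_v$ denote the differences of the data of the two trees, and $\chi_v=\Phi_v-\Phi_v'$. Thus $\chi_\emptyset=0$ and $\chi_{vi}=K_i\chi_v-\nu_{v,i}$. The gain at the midpoint is $\mathcal D/8$, where
$$\mathcal D=-2\sum_{|v|<R}I(\nu_v)-2\sum_{|v|=R}\alpha_v\Lambda(\chi_v).$$
We bound $\mathcal D$ from below for signed measures. Our measures have locally bounded densities and finite energy. By dominated convergence we may assume that the $\nu_{v,i}$ have compact support. Then all integrals below converge absolutely.

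Fix $v$, and write $\chi=\chi_v$, $\chi_i=\chi_{vi}$ and $\chi_0=0$. Let $[\ ,\ ]_\pm$ be the form with kernel $\log|e^s\pm e^{s'}|$. We claim that
$$I(\nu_v)=\sum_{i<p}\big([\chi_i,\chi_i]_--[\chi_i,\chi_{i+1}]_+\big)+\tfrac12[\chi_p,\chi_p]_--\tfrac12[\chi,\chi]_- .\tag{5.2}$$
To see this, put
$$a_j(y)=\int\log|y^{1/p}+q^je^s|\,d\chi,\qquad V_i^\pm(y)=\int\log|y\pm e^s|\,dK_i\chi .$$
The definition of $K_i$ gives $V_i^+=a_{1-i}+a_{3-i}+\dots+a_{i-1}$ and $V_i^-=a_{2-i}+a_{4-i}+\dots+a_i$. Since $a_j=a_{-j}$, we get
$$2V_i^-=V_{i-1}^++V_{i+1}^+\quad(i<p),\qquad V_p^--V_{p-1}^+=a_p .$$
The first identity says that the right side of (5.2), as a function of $\chi_1,\dots,\chi_{p-1}$, is stationary at $\chi_i=K_i\chi$. The second shows that it vanishes there. Its quadratic part is $I$, so (5.2) follows.

Now insert (4.1) into (5.2). Put $\zeta_j=\chi_{j+1}-\chi_j-\chi_p/p$, which has mass $m_j-m_{j+1}$. Using that $\chi_p$ is $\chi$ dilated by $p$, we find
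$$-2I(\nu_v)=\mathcal C_v+\sum_{i\le p}\Psi_{vi}-\Psi_v,$$
where $\Psi_v=\mathsf S(\chi_v)+2\alpha_v\Lambda(\chi_v)$ and
$$\mathcal C_v=\sum_{j=0}^{p-1}\mathsf B(\zeta_j)+\sum_{i<p}\big(\mathsf S(\chi_i)+2\mathsf T(\chi_i,\chi_{i+1})\big).$$
The sum over $v$ telescopes:
$$\mathcal D=\sum_{|v|<R}\mathcal C_v+\sum_{|v|=R}\mathsf S(\chi_v).\tag{5.3}$$

### 5.2. Proof of Proposition 5.1 – the estimate

Say that a form has *symbol* $f$ if it equals $\int_0^\infty f(\pi k)|\hat\chi(k)|^2\,dk/k$. The forms $\mathsf S$ and $\mathsf T$ have the positive symbols
$$\mathsf s(\theta)=\coth\theta-\frac1\theta,\qquad\mathsf t(\theta)=\frac1\theta-\frac1{\sinh\theta}=\mathsf s(\theta)-\mathsf s(\theta/2).$$
On measures of mass zero, $\mathsf B$ has symbol $1/\theta\ge\mathsf t$.

Let $x(\chi)=\mathsf T(\chi,\delta_0)/\sqrt{\log2}$ and $\mathsf T^\perp=\mathsf T-x^2$. Then $\mathsf T^\perp(\chi)=\min_a\mathsf T(\chi-a\delta_0)$. Since $\mathsf B$ does not see $\delta_0$, we have $\mathsf B\ge\mathsf T^\perp$.

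**Lemma 5.3.** Put $\mathsf P=\frac12(\mathsf S-\mathsf T)$, a nonnegative form.

(a) There is $\eta>0$ such that $\mathsf S+2\mathsf T-4x^2\ge\mathsf P+\eta\mathsf T$.

(b) We have $\mathsf P(\chi)-\mathsf P(K_p\chi)\ge(1-\frac1p)\mathsf T(K_p\chi)$.

*Proof.* (a) It suffices to show $8x^2\le(1-\eta)(\mathsf S+5\mathsf T)$ for some $\eta>0$. We have $\int_0^\infty\mathsf t\,d\theta/\theta=\log2$. So by Cauchy–Schwarz it is enough to prove
$$\int_0^\infty\Big(\frac{8\mathsf t}{\mathsf s+5\mathsf t}-1\Big)\frac{\mathsf t}\theta\,d\theta<0 .$$
Power series give $2\mathsf t\le\mathsf s\le\theta/3$. The inequality $\mathsf s\ge(\theta-1)\mathsf t$ is equivalent to $e^{-\theta}\ge1-\theta$. Hence the bracket is at most $8/\max(7,\theta+4)-1$.

The integral over $[0,4]$ is thus at most $\frac16(\frac37+\frac1{14})=\frac1{12}$. The integral over $[4,\infty)$ is at most
$$-\int_4^\infty\frac{\theta-4}{\theta+4}\Big(\frac1{\theta^2}-\frac1{\theta\sinh\theta}\Big)d\theta\le\frac14-\frac{\log2}2+\frac1{32\sinh4}<-0.09 .$$

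(b) In terms of symbols, the claim is
$$\mathsf s(p\theta)-\mathsf s(\theta)\ge2\big(1-\tfrac1p\big)\big(\mathsf s(2\theta)-\mathsf s(\theta)\big).$$
This follows from the convexity of $u\mapsto\mathsf s(1/u)$, whose derivative $(u\sinh(1/u))^{-2}-1$ is increasing. ∎

For any quadratic form $\mathsf Q$ we have
$$\sum_j\mathsf Q(\zeta_j)=2\sum_{i<p}\big(\mathsf Q(\chi_i)-\mathsf Q(\chi_i,\chi_{i+1})\big)+\big(1-\tfrac1p\big)\mathsf Q(\chi_p).$$
Write $x_i=x(\chi_i)$. Using this identity with $\mathsf Q=\mathsf T^\perp\le\mathsf B$ gives
$$\mathcal C_v\ge\sum_{i<p}\big(\mathsf S(\chi_i)+2\mathsf T^\perp(\chi_i)+2x_ix_{i+1}\big).$$
The same identity for the real numbers $(-1)^ix_i$ gives
$$2\sum_{i<p}x_ix_{i+1}\ge-2\sum_{i<p}x_i^2-\big(1-\tfrac1p\big)x_p^2 .$$
Since $x_p^2\le\mathsf T(\chi_p)$, Lemma 5.3 yields
$$\mathcal C_v\ge\sum_{i\le p}\mathsf P(\chi_{vi})-\mathsf P(\chi_v)+\eta\sum_{i<p}\mathsf T(\chi_{vi}).$$
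The $\mathsf P$-terms telescope in (5.3) and leave a nonnegative contribution at depth $R$. Therefore $\mathcal D\ge\eta\sum_{|v|<R}\sum_{i<p}\mathsf T(\chi_{vi})$, which proves Proposition 5.1. ∎

## 6. Questions

The approximations $h^R$ converge to the limit shape, but we have not described its fine structure.

**Question 6.1.** How does $h_{p,c}$ behave as $c\to0$? Does the log-periodicity found for $SL_2$ in [CEOT] reappear in $\beta_p(c)$?

Theorem 1.4 gives every summand the same weight. One can also weight summands by their dimensions.

**Question 6.2.** Is there a limit shape for the modular Plancherel measure $\dim D_\lambda\cdot\dim P_\lambda/n!$, where $P_\lambda$ is the projective cover of $D_\lambda$?

**Question 6.3.** Do Theorems 1.4 and 1.5 have analogs for orthogonal and symplectic groups, or for spin representations of symmetric groups?
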